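\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{note}[theorem]{Note}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\HC}{HC}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tot}{Tot}

\newcommand{\R}{\mathbf R}
\newcommand{\Sph}{\mathbf S}
\newcommand{\B}{\mathbf B}
\newcommand{\Hyp}{\mathbf H}
\newcommand{\QZ}{\mathbf Q/\mathbf Z}
\newcommand{\eps}{\varepsilon}

\title[Filling radius and Hausdorff content]
{The sharp filling radius inequality\\ for Hausdorff content\\
in Cartan--Hadamard manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
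We show that in a complete simply connected manifold of nonpositive
curvature, a $k$-cycle whose support has $k$-dimensional Hausdorff content
less than $\rho^k$ bounds within distance $\rho$ of its support. This is
optimal, and holds in all dimensions and codimensions, for arbitrary
coefficients. We also obtain an isoperimetric inequality for Hausdorff
content, and a local form of the filling radius estimate, both with absolute
constants. The main step is a sharp waist inequality for the Hausdorff
content of subsets of the sphere, proved by applying Morse theory to
potentials of spherical caps in hyperbolic space. Radial projections and
Alexander duality then carry it to nonpositive curvature.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M^n$ is a Cartan--Hadamard manifold, that is, a Riemannian
manifold which is complete, simply connected, and has sectional curvature at
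most zero. The conjecture that $M$ obeys the Euclidean isoperimetric
inequality was proved for $3\leq n\leq9$ by Chen, Ghomi, and Wang \cite{CGW},
and then in every dimension \cite{OpenAI1,ADNR} and codimension
\cite{OpenAI2}. In these results a cycle is measured by its area. We ask what
survives when it is measured by the \emph{Hausdorff content}
$$
\HC_k(X)\coloneqq\inf\Big\{\sum_i r_i^k:\ X\subset\bigcup_iB_{r_i}(c_i)\Big\}
$$
of its support, where $B_r(c)$ is the open geodesic ball of radius $r$ about
$c$, and $k\geq1$ is an integer. The content is finite for every compact set,
of any dimension, and may be arbitrarily small in comparison with the area.
Let $N_\rho(X)$ be the set of points at distance less than $\rho$ from $X$.
Chains are singular chains with coefficients in any abelian group $G$.

\begin{theorem}\label{thm:main}
Let $X\subset M$ be compact, and suppose that $\HC_k(X)<\rho^k$. Then every
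cycle of dimension at least $k$ in $X$ bounds a chain whose support $S$
satisfies
\begin{equation}\label{eq:main}
S\subset N_\rho(X),\qquad\text{and}\qquad \HC_{k+1}(S)\leq(6\rho)^{k+1}.
\end{equation}
\end{theorem}

The first assertion says that the filling radius of a $k$-cycle in $M$ is at
most $\HC_k^{1/k}$, and equality holds for round spheres in $\R^n$. In
particular, if a $k$-cycle links another cycle at distance at least $\rho$
from it, then its support has content at least $\rho^k$. With area in place
of content, this is Gehring's link problem, solved in $\R^n$ by Gage
\cite{Gage} and Bombieri--Simon \cite{BS}; see also \cite{Gromov83}. The
second assertion is an isoperimetric inequality for content. If we give up
the optimal constant, then the hypothesis may be made local:

\begin{theorem}\label{thm:local}
Let $X\subset M$ be compact, $R>0$, and suppose that
$$
\HC_k\big(X\cap \overline{B}_R(z)\big)<\Big(\frac{R}{16}\Big)^k
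\qquad\text{for all } z\in M.
$$
Then every cycle of dimension at least $k$ in $X$ bounds in $N_R(X)$.
\end{theorem}

Estimates of this kind were conjectured by Guth \cite{Guth} and established
by Liokumovich, Lishak, Nabutovsky, and Rotman \cite{LLNR}, with later
improvements by Papasoglu \cite{Papasoglu}, Nabutovsky \cite{Nabutovsky}, and
Avvakumov--Nabutovsky \cite{AN}. Those works apply to general metric or
Banach spaces and control the Urysohn width as well, but their constants grow
with $k$. To our knowledge the optimal constant in Theorem~\ref{thm:main} is
new even in $\R^n$. The main step in both proofs is a waist inequality on the
unit sphere $\Sph^N$:

\begin{theorem}\label{thm:waist}
Let $1\leq k\leq N$, let $E$ and $T$ be compact metric spaces, and suppose
that $T$ has covering dimension at most $N-k$. Let $f\colon E\to T$ and
$F\colon E\to\Sph^N$ be continuous, with $F_*\neq0$ on $H_N(E;G)$. Then there
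is $t\in T$ such that, whenever $F(f^{-1}(t))$ is covered by finitely many
open caps of radii $\alpha_i<\pi/2$,
\begin{equation}\label{eq:waist}
\sum_i\sin^k\alpha_i\ \geq\ \sum_i w_k(\alpha_i)\ \geq\ 1,
\qquad
w_k(\alpha)\coloneqq
\frac{\int_0^\alpha\sin^{k-1}\theta\,d\theta}
{\int_0^{\pi/2}\sin^{k-1}\theta\,d\theta}.
\end{equation}
\end{theorem}

It follows that every continuous map $\Sph^N\to\R^{N-k}$ has a fiber with
$\HC_k\geq1$ in $\R^{N+1}$, which is optimal, since $\HC_k(\Sph^N)\leq1$.
This is the counterpart for content of the waist theorems of Almgren and
Gromov \cite{Gromov83,Gromov03}. To prove it we view $\Sph^N$ as the ideal
boundary of hyperbolic space, and attach to each cap a function whose Hessian
has nonpositive trace on every $(k+1)$-plane. This property is preserved by
sums and by smoothed minima, and it forces superlevel sets to have no
homology in dimensions $k$ and higher.

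Several ingredients come from earlier work. Morse theory for functions with
such a trace condition goes back to Sha \cite{Sha} and Wu \cite{Wu}. Related
potentials, built from Patterson--Sullivan measures, were used by Kapovich
\cite{Kapovich} and Connell--McReynolds--Wang \cite{CMW} to bound the
homological dimension of discrete groups. Filling the fibers of a map over
the nerve of a cover is an argument of Gromov \cite{Gromov10} and Karasev
\cite{Karasev}, and the passage from waists to links through the Gauss map is
also due to Gromov \cite{Gromov83}.

In Section~\ref{sec:potentials} we construct the potentials and study their
superlevel sets. Section~\ref{sec:waist} proves Theorem~\ref{thm:waist}. In
Section~\ref{sec:radial} we obtain a filling criterion in terms of the radial
projections of $M$. Section~\ref{sec:proofs} completes the proofs, and
extends the filling radius estimate to fibers of maps and to negative upper
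curvature bounds, where it is again optimal (Theorem~\ref{thm:general}).

These results fall short of what is perhaps the main question left by
\cite{CGW,OpenAI1,OpenAI2}, namely the sharp isoperimetric inequality for
minimal submanifolds of $M$ which do not minimize area; see \cite{HX,LWZ} for
recent progress in $\R^n$. We do not prove that inequality. Our theorems
concern a different measure of size and do not imply the Cartan--Hadamard
inequality itself, and we do not claim that the constants $6$ and $16$ are
optimal.

\section{Potentials of Caps}\label{sec:potentials}

Fix $1\leq k\leq N$, and let
$$
\Hyp\coloneqq\big\{p=(p_0,p')\in\R\times\R^{N+1}:\ p_0^2-|p'|^2=1,\ p_0>0\big\}
$$
be the hyperboloid model of hyperbolic $(N+1)$-space, with metric $g$ and
origin $o\coloneqq(1,0)$. If $\ell$ is the restriction to $\Hyp$ of a linear
function $ap_0+\langle b,p'\rangle$, then
\begin{equation}\label{eq:linear}
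\nabla^2\ell=\ell\,g,\qquad |\nabla\ell|^2=\ell^2+|b|^2-a^2 .
\end{equation}
We say that a smooth function $\Phi$ on $\Hyp$ is \emph{admissible} if
$\tr_\Pi\nabla^2\Phi\leq0$ for every $(k+1)$-plane $\Pi$ tangent to $\Hyp$,
and \emph{strictly admissible} if these traces are all negative. By
\eqref{eq:linear}, $-p_0$ is strictly admissible.

\subsection{The potential of a single cap}
For $u\in\Sph^N$ and $0<\alpha<\pi/2$, let
$$
C(u,\alpha)\coloneqq\{\xi\in\Sph^N:\langle\xi,u\rangle>\cos\alpha\}
$$
be the open cap of radius $\alpha$ about $u$. The number $w_k(\alpha)$ in
\eqref{eq:waist} is the area of a cap of radius $\alpha$ in $\Sph^k$, divided
by that of a hemisphere. With $x\coloneqq\sin\alpha$,
$$
\int_0^\alpha\sin^{k-1}\theta\,d\theta
=x^k\int_0^1\frac{y^{k-1}\,dy}{\sqrt{1-x^2y^2}}
\leq x^k\int_0^1\frac{y^{k-1}\,dy}{\sqrt{1-y^2}}.
$$
Hence
\begin{equation}\label{eq:weight}
w_k(\alpha)\leq\sin^k\alpha,
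\end{equation}
which is the first inequality in \eqref{eq:waist}. For $s>0$ define
$\iota_s\colon\Sph^N\to\Hyp$ by
$\iota_s(\xi)\coloneqq(\cosh s,\,\xi\sinh s)$.

\begin{lemma}\label{lem:cap}
For every cap $C(u,\alpha)$ and every $0<c<1$ there is an admissible function
$h\colon\Hyp\to[0,c]$ such that $h(o)\leq w_k(\alpha)$, and
\begin{equation}\label{eq:cap}
h\big(\iota_s(\xi)\big)=c\qquad\text{whenever}\qquad
\langle\xi,u\rangle\tanh s\geq\cos\alpha .
\end{equation}
\end{lemma}

\begin{proof}
Put
$$
\ell(p)\coloneqq\frac{p_0\cos\alpha-\langle p',u\rangle}{\sin\alpha},
\qquad
v(x)\coloneqq
\frac{\int_x^\infty(1+y^2)^{-(k+1)/2}\,dy}
{\int_0^\infty(1+y^2)^{-(k+1)/2}\,dy}.
$$
By \eqref{eq:linear}, $\nabla^2\ell=\ell g$ and $|\nabla\ell|^2=1+\ell^2$.
The function $v$ is positive and decreasing on $\R$, with $v(0)=1$, and it
satisfies
$$
(1+x^2)v''+(k+1)xv'=0 .
$$
In particular $v''\geq0$ on $[0,\infty)$. So at points where $\ell\geq0$, for
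every $(k+1)$-plane $\Pi$,
$$
\tr_\Pi\nabla^2(v\circ\ell)
=v''\,|(\nabla\ell)^\top|^2+(k+1)\ell v'
\leq(1+\ell^2)v''+(k+1)\ell v'=0,
$$
where $(\cdot)^\top$ is the projection into $\Pi$.

By rounding the corner of $\min\{x,c\}$, we obtain a smooth concave
nondecreasing function $\tau\colon[0,\infty)\to[0,c]$ with $\tau(x)\leq x$,
and $\tau(x)=c$ for $x\geq(1+c)/2$. Set $h\coloneqq\tau\circ v\circ\ell$.
Then $h\equiv c$ on a neighborhood of $\{\ell\leq0\}$, which gives
\eqref{eq:cap}. On $\{\ell>0\}$ we have
$\nabla^2h\leq\tau'\,\nabla^2(v\circ\ell)$, since $\tau''\leq0$. As
$\tau'\geq0$, it follows that $h$ is admissible. Finally, the substitution
$y=\cot\theta$ shows that $v(\cot\alpha)=w_k(\alpha)$. Since
$\ell(o)=\cot\alpha$, we conclude that $h(o)\leq w_k(\alpha)$.
\end{proof}

\subsection{Superlevel sets}
The next fact replaces the minimal fillings which are available when cycles
are measured by area.

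\begin{proposition}\label{prop:morse}
Let $\Phi_1,\dots,\Phi_m$ be strictly admissible functions which tend to
$-\infty$ at infinity, let $b\in\R$, and set
$K\coloneqq\bigcap_a\{\Phi_a>b\}$. Then $H_j(K;G)=0$ for all $j\geq k$.
\end{proposition}

\begin{proof}
Since cycles have compact support, it suffices to show that each compact set
$A\subset K$ lies in a set $K'\subset K$ with $H_j(K';G)=0$ for $j\geq k$.
For $\beta>0$ put
$$
\Phi\coloneqq-\frac1\beta\log\sum_ae^{-\beta\Phi_a},
\qquad
\lambda_a\coloneqq e^{\beta(\Phi-\Phi_a)} .
$$
Then $\sum_a\lambda_a=1$, $d\Phi=\sum_a\lambda_a\,d\Phi_a$, and
$$
\nabla^2\Phi=\sum_a\lambda_a\nabla^2\Phi_a
-\beta\sum_a\lambda_a\,(d\Phi_a-d\Phi)\otimes(d\Phi_a-d\Phi).
$$
So $\Phi$ is strictly admissible. Furthermore,
$$
\min_a\Phi_a-\frac{\log m}{\beta}\leq\Phi\leq\min_a\Phi_a .
$$
Thus we may fix $\beta$ and $\delta>0$ so that $\Phi>b+3\delta$ on $A$.

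Strict admissibility is an open condition in the strong $C^2$ topology, in
which Morse functions are dense \cite[Ch.~6]{Hirsch}. Hence there is a
strictly admissible Morse function $\Psi$ with $|\Psi-\Phi|<\delta$. Let
$b'\in(b+\delta,b+2\delta)$ be a regular value of $\Psi$, and put
$K'\coloneqq\{\Psi\geq b'\}$. Then $A\subset K'\subset K$.

The function $-\Psi$ is proper and bounded below. Its index at each critical
point is at most $k$, for otherwise $\nabla^2\Psi$ would be positive definite
on a $(k+1)$-plane. So, up to homotopy, $\Hyp$ is obtained from the sublevel
set $K'$ of $-\Psi$ by attaching cells of dimension at most $k$
\cite[\S3]{Milnor}. Consequently $H_{j+1}(\Hyp,K';G)=0$ for $j\geq k$. As
$\Hyp$ is contractible and $k\geq1$, the exact sequence of the pair yields
$H_j(K';G)=0$.
\end{proof}

\section{The Waist Inequality}\label{sec:waist}

Call a compact set $A\subset\Sph^N$ \emph{small} if it is covered by finitely
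many open caps of radii $\alpha_i<\pi/2$ with $\sum_iw_k(\alpha_i)<1$. In
view of \eqref{eq:weight}, Theorem~\ref{thm:waist} asserts that some set
$F(f^{-1}(t))$ is not small. The proof encloses these sets in acyclic regions
of $\Hyp$ which miss the origin, and then assembles the regions over $T$.

\begin{proof}[Proof of Theorem~\ref{thm:waist}]
Put $q\coloneqq N-k$, and suppose that $F(f^{-1}(t))$ is small for every
$t\in T$. We show in three parts that $F_*=0$ on $H_N(E;G)$.

\emph{Part 1: the cover.}
Since $E$ is compact, the caps which cover $F(f^{-1}(t))$ also cover
$F(f^{-1}(\overline V))$ for some neighborhood $V$ of $t$. As $\dim T\leq q$,
these neighborhoods have a finite open refinement $V_1,\dots,V_m$ in which no
$q+2$ sets have a common point. Put $U_a\coloneqq f^{-1}(V_a)$. Then the
closure of each $F(U_a)$ is covered by finitely many caps
$C(u_{ai},\alpha_{ai})$, and we may choose $b$ and $c$ with
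$$
\max_a\sum_iw_k(\alpha_{ai})<b<c<1 .
$$

\emph{Part 2: the regions.}
Let $h_{ai}$ be the function which Lemma~\ref{lem:cap} assigns to
$C(u_{ai},\alpha_{ai})$ and $c$. By compactness there is $s>0$ such that, for
every $a$, each $\xi\in F(U_a)$ satisfies
$\langle\xi,u_{ai}\rangle\tanh s\geq\cos\alpha_{ai}$ for some $i$. Choose
$\eps>0$ with $\eps\cosh s<c-b$, and set
$$
\Phi_a\coloneqq\sum_ih_{ai}-\eps p_0,\qquad K_a\coloneqq\{\Phi_a>b\}.
$$
Each $\Phi_a$ is strictly admissible and tends to $-\infty$ at infinity.
Moreover $\Phi_a(o)<b$, while $\Phi_a\geq c-\eps\cosh s>b$ on
$\iota_s(F(U_a))$, by \eqref{eq:cap} and since $h_{ai}\geq0$. Thus
\begin{equation}\label{eq:carrier}
\iota_s\big(F(U_a)\big)\subset K_a\subset\Hyp\setminus\{o\}.
\end{equation}

\emph{Part 3: the assembly.}
For $\sigma\subset\{1,\dots,m\}$ write
$U_\sigma\coloneqq\bigcap_{a\in\sigma}U_a$ and
$K_\sigma\coloneqq\bigcap_{a\in\sigma}K_a$. Let $\mathcal N_i$ be the
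collection of all $\sigma$ with $i+1$ elements and $U_\sigma\neq\varnothing$.
Then $\mathcal N_i$ is empty for $i>q$. Consider the double complexes
$$
D_{i,j}\coloneqq\bigoplus_{\sigma\in\mathcal N_i}C_j(U_\sigma;G),
\qquad
D'_{i,j}\coloneqq\bigoplus_{\sigma\in\mathcal N_i}C_j(K_\sigma;G),
$$
whose differentials are the singular boundary and the alternating sum of
inclusions. By \eqref{eq:carrier}, $\iota_s\circ F$ induces a map $D\to D'$.
Summing over the column $i=0$ gives the vertical chain maps in the
commutative diagram
$$
\begin{array}{ccc}
\Tot D&\longrightarrow&\Tot D'\\[2pt]
\downarrow&&\downarrow\\[2pt]
C_*(E;G)&\xrightarrow{\ \iota_s\circ F\ }&C_*(\Hyp\setminus\{o\};G).
\end{array}
$$
The left one induces an isomorphism in homology, by the Mayer--Vietoris
principle for the open cover $\{U_a\}$ \cite[\S15]{BottTu}. By
Proposition~\ref{prop:morse}, each column of $D'$ has homology only in
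degrees $j\leq k-1$, and only the columns with $i\leq q$ are nonzero.
Filtering by columns, we find that $\Tot D'$ has no homology in degrees above
$q+k-1=N-1$. Hence $\iota_s\circ F$ vanishes on $H_N(E;G)$. Since
$\iota_s\colon\Sph^N\to\Hyp\setminus\{o\}$ is a homotopy equivalence, so does
$F$.
\end{proof}

\section{Radial Projections}\label{sec:radial}

We now return to $M$, and assume that its curvature is at most $-\kappa^2$,
where $\kappa\geq0$. Put $\sn r\coloneqq\sinh(\kappa r)/\kappa$, or
$\sn r\coloneqq r$ if $\kappa=0$. Since $M$ is diffeomorphic to $\R^n$, we may
identify all its tangent spaces with $\R^n$ by a global orthonormal frame.
Set
$$
L(z,x)\coloneqq\exp_z^{-1}(x)\in\R^n,
\qquad
P_z(x)\coloneqq\frac{L(z,x)}{|L(z,x)|}\in\Sph^{n-1}\quad(x\neq z).
$$
By Rauch's theorem, $L(z,\cdot)$ is $1$-Lipschitz.

\subsection{Visual size of balls}
The curvature enters the sharp estimate only through the following
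comparison.

\begin{lemma}\label{lem:angle}
Let $0<r<\rho$, $x\in B_r(c)$, and suppose that at least one of $x$ and $c$ is
at distance $\rho$ or more from $z$. Then $x,c\neq z$, and
$$
P_z(x)\in C\big(P_z(c),\alpha\big),
\qquad\text{where}\qquad
\sin\alpha=\frac{\sn r}{\sn\rho}.
$$
\end{lemma}

\begin{proof}
The first claim holds because $\dist(x,c)<\rho$. The angle of the triangle
$xzc$ at $z$ is at most the corresponding angle $\theta$ of the triangle with
the same side lengths in the plane of curvature $-\kappa^2$
\cite[Ch.~II.1]{BH}. The side opposite to $\theta$ has length less than $r$,
and another side has length at least $\rho$. So $\theta<\pi/2$, and the law
of sines gives $\sin\theta<\sn r/\sn\rho$.
\end{proof}

\subsection{Linking}
The map $(z,x)\mapsto(z,L(z,x))$ is a diffeomorphism from the complement of
the diagonal in $M\times M$ to $M\times(\R^n\setminus\{0\})$. Hence
$$
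P(z,x)\coloneqq P_z(x)
$$
is a homotopy equivalence from that complement to $\Sph^{n-1}$. The same is
true of the usual Gauss map $(x-z)/|x-z|$, formed through any diffeomorphism
$M\simeq\R^n$. So, up to sign, $P$ computes linking numbers.

Put $G^*\coloneqq\Hom(G,\QZ)$. If $\eta$ and $\zeta$ are chains with
coefficients in $G^*$ and $G$ respectively, we regard $\eta\times\zeta$ as a
chain with coefficients in $\QZ$.

\begin{lemma}\label{lem:duality}
Let $Z\subset O\subset M$, with $Z$ compact and $O$ open, and let $\zeta$ be
a $j$-cycle in $Z$, $j\geq1$, which does not bound in $O$. Then $j\leq n-1$,
and there are a finite simplicial complex $Y\subset M\setminus Z$ of
dimension $n-1-j$, and a reduced $(n-1-j)$-cycle $\eta$ in $Y$ with
coefficients in $G^*$, such that
\begin{equation}\label{eq:link}
P_*[\eta\times\zeta]\neq0\qquad\text{in}\quad H_{n-1}(\Sph^{n-1};\QZ).
\end{equation}
\end{lemma}

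\begin{proof}
Choose a compact smooth domain $\Omega$ with $Z\subset\Omega\subset O$. Then
$[\zeta]\neq0$ in $H_j(\Omega;G)$, so $j\leq n-1$. Homomorphisms to $\QZ$
separate the elements of any abelian group. Furthermore, as $\QZ$ is
divisible, $\Hom(H_j(\Omega;G),\QZ)=H^j(\Omega;G^*)$. Thus some class in
$H^j(\Omega;G^*)$ does not vanish on $\zeta$. By Alexander duality
\cite[\S6.2]{Spanier}, this class is given by the linking number with an
element of $\widetilde H_{n-1-j}(M\setminus\Omega;G^*)$. Represent that
element by a simplicial cycle $\eta$ in a triangulation of
$M\setminus\Omega$, and let $Y$ be its support.
\end{proof}

\subsection{The filling criterion}
The next result says that a cycle can be filled while avoiding all the points
from which it looks small. Here smallness in $\Sph^{n-1}$ is defined as in
Section~\ref{sec:waist}.

\begin{proposition}\label{prop:criterion}
Let $X\subset Z\subset M$ be compact sets, and $f\colon X\to T$ be a
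continuous map to a compact metric space of dimension at most $q$. Suppose
that $P_z(f^{-1}(t))$ is small for all $z\in M\setminus Z$ and $t\in T$. Then
every cycle of dimension $j\geq k+q$ in $X$ bounds in every open set which
contains $Z$.
\end{proposition}

\begin{proof}
Suppose that a $j$-cycle $\zeta$ in $X$ does not, and take $Y$ and $\eta$
from Lemma~\ref{lem:duality}. By \eqref{eq:link}, the map
$P\colon Y\times X\to\Sph^{n-1}$ is nonzero on $H_{n-1}(Y\times X;\QZ)$. By
the product inequality for covering dimension \cite{Engelking},
$$
\dim(Y\times T)\leq n-1-j+q\leq n-1-k .
$$
So Theorem~\ref{thm:waist} applies, with $N=n-1$, to $P$ and the map
$\mathrm{id}\times f\colon Y\times X\to Y\times T$. It yields
$(z,t)\in Y\times T$ such that $P_z(f^{-1}(t))$ is not small. This is a
contradiction, because $z\notin Z$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:local}}
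\label{sec:proofs}

\subsection{The filling radius}
We first establish a more general form of the first assertion of
Theorem~\ref{thm:main}, which corresponds to $\kappa=0$ and a constant map
$f$.

\begin{theorem}\label{thm:general}
Let $M$ have curvature at most $-\kappa^2\leq0$, let $X\subset M$ be compact,
and let $f\colon X\to T$ be a continuous map to a compact metric space of
dimension at most $q$. Suppose that each fiber of $f$ is covered by finitely
many balls of radii $r_i<\rho$ with
\begin{equation}\label{eq:general}
\sum_iw_k\Big(\arcsin\frac{\sn r_i}{\sn\rho}\Big)<1,
\end{equation}
which holds, in particular, if $\sum_i\sn^kr_i<\sn^k\rho$. Then every cycle
of dimension at least $k+q$ in $X$ bounds in $N_\rho(X)$.
\end{theorem}

\begin{proof}
The second condition implies \eqref{eq:general} by \eqref{eq:weight}. A
family of open balls which covers one fiber covers the nearby fibers as well,
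so finitely many families suffice for all fibers. Hence there is $\rho'<\rho$
such that the hypothesis still holds with $\rho'$ in place of $\rho$. Let $Z$
be the closure of $N_{\rho'}(X)$. If $z\notin Z$, then all points of $X$ are
farther than $\rho'$ from $z$. So, by Lemma~\ref{lem:angle}, $P_z$ maps the
part of $X$ in a ball of radius $r_i$ into a cap of radius
$\arcsin(\sn r_i/\sn\rho')$. Thus $P_z(f^{-1}(t))$ is small for all $t$, and
Proposition~\ref{prop:criterion} applies to the open set
$N_\rho(X)\supset Z$.
\end{proof}

\begin{note}\label{note:sharp}
The radius in Theorem~\ref{thm:general} is optimal for all $\kappa$, $k$,
$q$, and $n>k+q$. Let $M$ have constant curvature $-\kappa^2$, and let $X$ be
a sphere of radius $\rho$ in a totally geodesic subspace of dimension
$k+q+1$. A single ball of any radius greater than $\rho$ covers $X$, so the
hypothesis holds with any larger number in place of $\rho$. On the other
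hand, $N_\rho(X)$ misses the orthogonal subspace through the center of $X$,
and the complement of that subspace retracts onto $X$. So $X$ does not bound
in $N_\rho(X)$. Taking $M=\R^{N+1}$ and $X=\Sph^N$, we also obtain the bound
$\HC_k\geq1$ for some fiber of any map $\Sph^N\to\R^{N-k}$, as stated in the
introduction.
\end{note}

\begin{note}
As $\alpha\to0$, $w_k(\alpha)$ is asymptotic to $2|\B^k|\alpha^k/|\Sph^k|$,
where $\B^k$ is the unit ball in $\R^k$. So \eqref{eq:general} also holds
when $\kappa=0$ and the fibers have spherical Hausdorff measure less than
$|\Sph^k|\rho^k/2$. This is half of the sharp threshold for area in
\cite{BS}. Thus our estimate is optimal for content, and within a factor of
two for area.
\end{note}

\subsection{The isoperimetric inequality}
To control the content of the filling, we use the other case of
Lemma~\ref{lem:angle}, where it is the center of the ball that is far from
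$z$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\kappa=0$, and cover $X$ by finitely many balls $B_{r_i}(c_i)$ with
$\rho_1^k\coloneqq\sum_ir_i^k<\rho^k$. Put
$\mu\coloneqq\sum_ir_i^k\delta_{c_i}$, and
$$
Z_0\coloneqq\Big\{z\in M:\int\frac{d\mu(y)}{\dist(z,y)^k}\geq1\Big\},
\qquad
Z\coloneqq Z_0\cap\overline{N_{\rho_1}(X)} .
$$
These sets are compact and contain $X$. We claim that $P_z(X)$ is small for
$z\notin Z$. If $z\notin Z_0$, then $\dist(z,c_i)>r_i$ for all $i$, and
Lemma~\ref{lem:angle} covers $P_z(X)$ by caps with
$\sin\alpha_i=r_i/\dist(z,c_i)$. If $\dist(z,X)>\rho_1$, then it does so with
$\sin\alpha_i=r_i/\dist(z,X)$. In either case $\sum_i\sin^k\alpha_i<1$, and
the claim follows from \eqref{eq:weight}. By
Proposition~\ref{prop:criterion}, every cycle of dimension at least $k$ in
$X$ bounds in every neighborhood of $Z$. As $Z\subset N_\rho(X)$, it remains
to cover $Z_0$ by open balls the $(k+1)$th powers of whose radii add up to at
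most $(6\rho)^{k+1}$.

Put $A\coloneqq(k+1)^{1/k}\rho_1\leq2\rho_1$. For each $z\in Z_0$ there is
$a_z>0$ such that
\begin{equation}\label{eq:heavy}
\mu\big(\overline B_{a_z}(z)\big)\geq\rho_1^k\,(a_z/A)^{k+1}.
\end{equation}
Indeed, otherwise
\begin{multline*}
\int\frac{d\mu(y)}{\dist(z,y)^k}
=k\int_0^\infty\frac{\mu(\overline B_a(z))}{a^{k+1}}\,da\\
<k\rho_1^k\Big(\int_0^A\frac{da}{A^{k+1}}
+\int_A^\infty\frac{da}{a^{k+1}}\Big)
=\frac{(k+1)\rho_1^k}{A^k}=1 .
\end{multline*}
Let $\lambda\coloneqq\rho/\rho_1>1$. Finitely many of the balls
$B_{\lambda a_z}(z)$ cover $Z_0$. By Vitali's lemma, some of these, with
centers $z_l$, are pairwise disjoint and cover $Z_0$ once their radii are
tripled. The closed balls in \eqref{eq:heavy} about the points $z_l$ are then
disjoint, and $\mu(M)=\rho_1^k$. So $\sum_la_{z_l}^{k+1}\leq A^{k+1}$, and
$$
\sum_l(3\lambda a_{z_l})^{k+1}\leq(3\lambda A)^{k+1}\leq(6\rho)^{k+1}.
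$$
Filling the cycle in the intersection of $N_\rho(X)$ with the union of the
tripled balls gives \eqref{eq:main}.
\end{proof}

\subsection{The local estimate}
Here we apply the waist inequality one dimension higher, to the one-point
compactifications of the tangent spaces. The distant part of $X$ then
occupies a single cap.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
After rescaling we may assume that $R=4$. Suppose that a $j$-cycle $\zeta$ in
$X$, $j\geq k$, does not bound in $N_4(X)$. Apply Lemma~\ref{lem:duality},
with $Z$ the closure of $N_{3.9}(X)$, to obtain $Y$ and $\eta$. Let $W$ be
the abstract cone over $Y$, so that $\dim W=n-j\leq n-k$. Since $M$ is
contractible, the inclusion of $Y$ extends to a map $z\colon W\to M$.
Furthermore, $\eta=\partial\omega$ for some chain $\omega$ in $W$. All
homology groups below have coefficients in $\QZ$.

Put $\Lambda\coloneqq\{\xi\in\R^n:|\xi|\geq3.9\}$. Then
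$(w,x)\mapsto L(z(w),x)$ is a map of pairs
$(W\times X,Y\times X)\to(\R^n,\Lambda)$. The image of $[\omega\times\zeta]$
in $H_n(\R^n,\Lambda)$ is nonzero, since its boundary is the class in
\eqref{eq:link}.

Let $\sigma\colon\R^n\to\Sph^n\setminus\{\infty\}$ be the inverse
stereographic projection, which is $2$-Lipschitz as a map into $\R^{n+1}$.
The set $\sigma(\{|\xi|\geq3.8\})$ lies in the open cap $C_\infty$ of radius
$\pi/6$ about the pole $\infty$, because $7.6/(1+3.8^2)<1/2$. By stretching
the shell $3.8\leq|\xi|\leq3.9$ radially, we obtain a map
$\varphi\colon\R^n\to\Sph^n$ which equals $\sigma$ for $|\xi|\leq3.8$, takes
values in $C_\infty$ elsewhere, sends $\Lambda$ to $\infty$, and induces an
isomorphism $H_n(\R^n,\Lambda)\to H_n(\Sph^n,\infty)$. Consider the compact
set
$$
E\coloneqq\big\{\big(w,\varphi(L(z(w),x))\big):w\in W,\ x\in X\big\}
\subset W\times\Sph^n .
$$
Then $\omega\times\zeta$ determines a class in $H_n(E,Y\times\{\infty\})$
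whose projection to $H_n(\Sph^n,\infty)$ is nonzero. As $\dim Y\leq n-2$, we
have $H_{n-1}(Y)=0$, so this class comes from $H_n(E)$. Thus
Theorem~\ref{thm:waist} applies, with $N=n$, to the two projections of $E$.
It yields a point $z_0=z(w)$ such that $\varphi(L(z_0,X))$ is not small.

On the other hand, $X\cap\overline B_4(z_0)$ is covered by finitely many
balls $B_{r_i}(c_i)$ with $\sum_ir_i^k<4^{-k}$. The map
$\sigma\circ L(z_0,\cdot)$ is $2$-Lipschitz, so it sends $B_{r_i}(c_i)$ to
points at Euclidean distance less than $2r_i<1/2$ from a point of $\Sph^n$.
Such points lie in an open cap of radius $\alpha_i$ with $\sin\alpha_i=2r_i$.
These caps, together with $C_\infty$, cover $\varphi(L(z_0,X))$, and
$$
\sin^k\frac\pi6+\sum_i\sin^k\alpha_i<2^{-k}+2^{-k}\leq1 .
$$
So this set is small by \eqref{eq:weight}, which is the desired
contradiction.
\end{proof}

\end{document}
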